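\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate,tikz-cd,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem*{introqu}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\wh}{\widehat}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}

\title{Outer automorphism groups of residually finite groups and the congruence subgroup problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that every countable group is the outer automorphism group of a finitely generated, residually finite group, answering a question of Bumagin and Wise. More generally, every homomorphism from a countable group to a countably based profinite group occurs as the natural map $\Out(N)\to\Out(\wh N)$, for a two-generator, torsion-free, residually finite group $N$ whose profinite completion depends only on the target. This determines which congruence kernels are possible for outer automorphism groups of finitely generated groups.
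\end{abstract}

This paper answers two questions about the outer automorphism group of a finitely generated, residually finite group $N$. By a classical theorem of Baumslag, $\Aut(N)$ is again residually finite. Bumagin and Wise asked whether any restriction survives in $\Out(N)$ \cite{BW}.

\begin{introqu}[Bumagin--Wise]
Is every countable group $Q$ isomorphic to $\Out(N)$ for some finitely generated, residually finite group $N$?
\end{introqu}
\noindent They showed that every countable $Q$ occurs if residual finiteness is dropped, and that $N$ can be made residually finite when $Q$ is finitely presented. Finite groups had been realised earlier by Kojima \cite{Koj}. Logan went on to realise the finitely generated, recursively presented groups up to index two \cite{Log15}, a continuum of groups that are not recursively presented \cite{Log16}, and the finitely generated, residually finite groups \cite{Log19}. As far as we know, the general case has remained open.

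The second question concerns the action of $\Out(N)$ on the profinite completion $\wh N$. The kernel of the induced map $\wh{\Out(N)}\to\Out(\wh N)$ is the \emph{congruence kernel}, and the \emph{congruence subgroup problem} is the problem of computing it (see \cite{BEL}). It is trivial when $N=\mathbb{Z}^n$ with $n\geq 3$ \cite{BMS} and when $N$ is free of rank two \cite{Asa}, but it is infinite when $N=\mathbb{Z}^2$. The last two examples have the same outer automorphism group, which suggests an inverse problem in the spirit of Bumagin and Wise.

\begin{introqu}[Inverse congruence subgroup problem]
Which homomorphisms arise as $\Out(N)\to\Out(\wh N)$, for $N$ finitely generated and residually finite?
\end{introqu}
\noindent Two conditions are clearly necessary: the source must be countable, and the target must be a countably based profinite group. Our main theorem says that they are sufficient, and that $\wh N$ may be chosen before the source is specified.

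\begin{letterthm}\label{thm:main}
Let $\Pi$ be a countably based profinite group. There is a profinite group $P$ with $\Out(P)\cong\Pi$ that has the following property. For every countable group $Q$ and every homomorphism $f:Q\to\Pi$, there is a two-generator, torsion-free, residually finite group $N$ with $\wh N\cong P$, together with a commutative square
\begin{center}
\begin{tikzcd}
\Out(N)\arrow{r}\arrow{d}{\cong}&\Out(\wh N)\arrow{d}{\cong}\\
Q\arrow{r}{f}&\Pi
\end{tikzcd}
\end{center}
whose top arrow is the natural map.
\end{letterthm}

The homomorphism $f$ need not be injective, and its image need not be dense. Already the case $\Pi=1$ answers the question of Bumagin and Wise, using groups that cannot be told apart by their finite quotients.

\begin{letterthm}\label{thm:BW}
Every countable group is isomorphic to $\Out(N)$ for some two-generator, torsion-free, residually finite group $N$. All of these groups $N$ can be chosen to have the same profinite completion.
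\end{letterthm}

Uncountable families of finitely generated, residually finite groups with a common completion were first found by Pyber \cite{Pyb} (see also \cite{Nek}). Theorem \ref{thm:BW} shows that $\Out(N)$ can take every possible value on one such family. At the other extreme, the case $Q=1$ of Theorem \ref{thm:main} shows that every countably based profinite group is the outer automorphism group of a two-generator profinite group. For finite groups, Cornulier and Sambale proved that a finite group suffices \cite{Sam}.

We also obtain a complete list of congruence kernels.

\begin{letterthm}\label{thm:CSP}
Let $Q$ be a countable group and let $C$ be a closed normal subgroup of $\wh Q$. There is a finitely generated, residually finite group $N$ with $\Out(N)\cong Q$ and congruence kernel $C$ if and only if $\wh Q/C$ is countably based. In particular, every finitely generated group has the congruence subgroup property with respect to some $N$.
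\end{letterthm}

There are only countably many finitely presented groups, so $N$ cannot be made finitely presented in general. Moreover, $N$ is built for the purpose, and our results do not decide the congruence subgroup problem for free groups or surface groups.

\subsection*{Sketch proof}

The guiding idea comes from Wilton's conditional proof of the congruence subgroup property for mapping class groups \cite{Wil}. He regards a surface group as the normal subgroup in the Birman exact sequence. He then uses \emph{omnipotence} in the middle group to construct a finite quotient in which chosen elements of the normal subgroup have different orders. An automorphism that descends to the quotient cannot send one of these elements to another, and this confines it to a prescribed subgroup.

Wilton obtains omnipotence from the hypothesis that hyperbolic groups are residually finite, which has since been disproved \cite{OAI}. In a realisation problem, however, we get to choose the middle group. We shall construct a commutative diagram
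\begin{center}
\begin{tikzcd}
1\arrow{r}&N\arrow{r}\arrow{d}&G\arrow{r}\arrow{d}&Q\arrow{r}\arrow{d}{f}&1\\
1\arrow{r}&P\arrow{r}&E\arrow{r}&\Pi\arrow{r}&1
\end{tikzcd}
\end{center}
with $P=\wh N$, $G=\Aut(N)$ and $E=\Aut(P)$. The group $G$ is a direct limit of small-cancellation groups $G_k$. These are virtually special, so omnipotence holds in them unconditionally. The group $E$ is an inverse limit of finite groups $E_k$, and there are homomorphisms $G_k\to E_k$ which all later relators must respect. The remaining task is to get rid of unwanted automorphisms, and in each case we do so by comparing orders.

There are countably many candidates $\phi$ for an automorphism of $N$. If $\phi$ is not conjugation by an element of $G_k$, then omnipotence gives a finite quotient in which some $y$ and $\phi(y)$ have different orders. We convert this discrepancy into a relator that $\phi$ fails to preserve.

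The candidates for an automorphism of $P$ cannot be listed, so we must deal with many at once. We choose $E_{k+1}$ to be a quotient of an auxiliary group $H$, in which a finite subgroup $\Phi$ has been planted. The group $\Phi$ has a central element of prime order $p$, and $\wh H$ has just one conjugacy class of subgroups of that order. Automorphisms therefore preserve $\Phi$ up to conjugacy. Since $\Phi$ surjects the previous finite quotient of $N$, and is itself rigidified by elements of distinct orders, this determines their action on that quotient.

Several other ingredients have precedents. The relators that make $N$ normal are those of Rips \cite{Rips}, as in \cite{BW}. Osajda used Agol's theorem to preserve finite quotients through an infinite sequence of small-cancellation relators \cite{Osa}. Minasyan controlled outer automorphism groups of limits by means of commensurating automorphisms \cite{Min}. The use of goodness to study torsion in a profinite completion appears in \cite{MZ}.

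\subsection*{Outline}

In \S\ref{sec:prelim} we fix notation for finite quotients and their automorphisms. Section \ref{sec:padded} introduces a convenient class of small-cancellation presentations. In \S\ref{sec:omni} we use omnipotence to destroy automorphisms of $N$, and \S\ref{sec:rigid} does the corresponding work for $\wh N$. The three theorems are proved in \S\ref{sec:proof}.

\section{Preliminaries on finite quotients}\label{sec:prelim}

The facts in this section are standard. Let $N$ be a finitely generated group, either abstract or profinite. Homomorphisms between profinite groups are understood to be continuous.

Write $N[j]$ for the intersection of the kernels of all homomorphisms from $N$ to groups of order at most $j$. It is characteristic and of finite index. For $j\leq j'$, the subgroup $N[j]/N[j']$ is characteristic in $N/N[j']$, and
\[
\Aut(\wh N)=\varprojlim_j\Aut(N/N[j])\,.
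\]
Thus $\Aut(\wh N)$ and $\Out(\wh N)$ are countably based profinite groups.

\begin{definition}[Congruence subgroups]
A subgroup of $\Out(N)$ is a \emph{congruence subgroup} if it contains the kernel of $\Out(N)\to\Out(N/N[j])$ for some $j$. If all subgroups of finite index are of this kind, then $\Out(N)$ has the \emph{congruence subgroup property} with respect to $N$. Equivalently, the congruence kernel is trivial.
\end{definition}

We shall need finite quotients that stay characteristic as relations are added.

\begin{definition}[Saturated quotients]
A surjection $\theta:N\to P$ onto a finite group is \emph{saturated} if every homomorphism from $N$ to a group of order at most $|P|$ factors through $\theta$. Equivalently, $\ker\theta=N[|P|]$.
\end{definition}

\begin{remark}\label{rem:saturated}
Suppose that a saturated map $N\to P$ factors through a quotient $N'$ of $N$. Then $N'\to P$ is also saturated. In particular, every automorphism of $N'$, or of $\wh{N'}$, induces an automorphism of $P$.
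\end{remark}

\section{Padded presentations}\label{sec:padded}

Let $\F$ be a free product of finitely many groups, each of which is either finite or infinite cyclic with a chosen generator. The length $|w|$ of an element of $\F$ is the number of syllables in its normal form. A \emph{letter} is a chosen generator, the inverse of one, or a non-trivial element of a finite factor. A \emph{pad} is an element $c^n$, where $c$ is a chosen generator and $n\geq 2$.

\begin{definition}[Padded presentations]
A finite set $R$ of cyclically reduced elements of $\F$ is \emph{padded} if:
\begin{enumerate}[(a)]
\item every $r\in R$ has length at least $100$, and each of its syllables is a letter or a pad;
\item among any four cyclically consecutive syllables of any $r\in R$, there is a pad;
\item no pad occurs twice in $R$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:sc}
Let $R$ be padded and let $G=\F/\ncl{R}$.
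\begin{enumerate}[(i)]
\item If $1\neq w\in\F$ is trivial in $G$, then the normal form of $w$ contains more than two thirds of a cyclic permutation of $r^{\pm1}$, for some $r\in R$. In particular, $|w|>66$.
\item Every non-trivial element of finite order in $G$ is conjugate into a finite factor.
\item The group $G$ is hyperbolic and virtually compact special.
\item If $z\neq 1$ is central in a finite factor $\Phi$, then $C_G(z)=\Phi$.
\end{enumerate}
\end{lemma}
\begin{proof}
All syllables of a piece, except perhaps the first and last, are whole syllables of the relators concerned. A pad determines the relator in which it lies, its position there, and the direction of reading. Hence pieces have length at most five, and $R$ satisfies the condition $C'(1/19)$ over the free product. By (c), no relator is a proper power. Items (i) and (ii) now follow from Greendlinger's lemma and the torsion theorem for free products \cite[\S\S V.9--10]{LS}.

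A quotient of a free product by finitely many $C'(1/6)$ relators is hyperbolic if the factors are \cite{Pan}. It acts geometrically on a CAT(0) cube complex if the factors do \cite{MS}. Hyperbolic groups with such an action are virtually compact special \cite{Agol}. This gives (iii).

For (iv), suppose that an element outside $\Phi$ commutes with $z$. So does everything in its $(\Phi,\Phi)$-double coset. Let $g\in\F$ be a shortest word representing an element of this double coset. Then $g$ neither begins nor ends in $\Phi$, and contains at most half of any relator. The word $gzg^{-1}z^{-1}$ is in normal form and is trivial in $G$, so it has a subword $s$ that is more than two thirds of a relator $r$. This subword must meet each of $g$ and $g^{-1}$ in more than $|r|/6-2>4$ syllables. Hence $s$ contains the last four syllables of $g$ and also their inverses. By (b), $r$ contains both a pad and its inverse, contradicting (a).
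\end{proof}

The advantage of these presentations is that any word can be turned into a relator without changing its image in a given finite group.

\begin{definition}[Padding]
Let $c$ and $c'$ generate different infinite cyclic factors, and let $w$ be a non-empty string of letters, not necessarily reduced. A \emph{$d$-padding} of $w$ by $c$ and $c'$ is obtained by inserting, after each letter, a non-empty alternating product of pads $c^n$ and $(c')^n$. We require every exponent $n$ to be divisible by $d$, and cyclically adjacent syllables of the result to lie in different factors.

There is one variant. If $w$ begins with a block $tct^{-1}$ or $tc't^{-1}$, where $t$ is a letter of a third factor, we may \emph{protect} the block by inserting nothing inside it.
\end{definition}

\begin{remark}\label{rem:padding}
Given a padded set $R$ and finitely many strings, we can choose arbitrarily long $d$-paddings of them whose union with $R$ is padded: it suffices to use new exponents. Paddings will always be chosen in this way. A string and its $d$-paddings have the same image in any group of exponent dividing $d$, and also in $\F/\ncl{c,c'}$.
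\end{remark}

The finite stages of our construction are the following objects. Until \S\ref{sec:proof}, $E$ denotes a finite group and $P$ a normal subgroup of $E$.

\begin{definition}[Models]
A \emph{model over $(E,P)$} is a group
\[
G=\langle a,b,x_1,\ldots,x_m\mid R\rangle
\]
together with a homomorphism $\theta:G\to E$, such that $R$ is padded, $N=\langle a,b\rangle$ is normal in $G$, and $\theta(N)=P$. The model is \emph{saturated} if $\theta|_N$ is. An \emph{extension} of a model is a model obtained by adjoining further generators $x_i$ and further relators, without changing $\theta$ on the old generators.
\end{definition}

By Lemma \ref{lem:sc}, a model is torsion-free, hyperbolic and virtually compact special, and $N$ is non-abelian. Passing to an extension $G'$ replaces $N$ by a quotient $N'$. Hence extensions of saturated models are saturated.

\begin{lemma}\label{lem:moves}
Let $G$ be a model over $(E,P)$.
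\begin{enumerate}[(i)]
\item For any $e\in E$, there is an extension $G'$ with one new generator $x$, such that $\theta(x)=e$ and $G'/N'=(G/N)*\langle x\rangle$.
\item For any word $w$ in the $x_i$ with $\theta(w)\in P$, there is an extension $G'$ with no new generators such that $G'/N'=(G/N)/\ncl{w}$.
\item There is a saturated extension $G'$ with no new generators such that $G'/N'=G/N$.
\end{enumerate}
\end{lemma}
\begin{proof}
All paddings are by $a$ and $b$. For (i), take $c\in\{a,b\}$ and $\epsilon=\pm1$. Since $P$ is normal, there is a word $n$ in $a$ and $b$ with $\theta(x^\epsilon cx^{-\epsilon}n)=1$. Adjoin an $|E|$-padding of $x^\epsilon cx^{-\epsilon}n$ that protects the initial block. The four relators obtained in this way make $x$ normalise $\langle a,b\rangle$, and they are trivial modulo $\ncl{a,b}$.

For (ii), choose a word $n$ in $a$ and $b$ with $\theta(wn)=1$, and adjoin an $|E|$-padding of $wn$.

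For (iii), note that up to isomorphism there are only finitely many homomorphisms $\rho$ from $N$ to groups of order at most $|P|$. For each $\rho$ that does not factor through $\theta$, choose a word $n_\rho$ in $a$ and $b$ with $\theta(n_\rho)=1$ and $\rho(n_\rho)\neq1$, and adjoin a $|P|!$-padding of $n_\rho$. Then $\theta$ descends to $G'$, but none of these $\rho$ descends to $N'$.
\end{proof}

\section{Omnipotence}\label{sec:omni}

Two elements of infinite order are \emph{independent} if no non-trivial power of one is conjugate to a power of the other. Wise introduced omnipotence in \cite{Wise00} and established it for virtually special hyperbolic groups \cite[Theorem 16.6]{Wise21}. We need it only for pairs.

\begin{theorem}[Wise]\label{thm:omnipotence}
Let $y_1$ and $y_2$ be independent elements of a virtually compact special hyperbolic group $G$. There is an integer $K\geq1$ such that, for all $n_1,n_2\geq1$, some homomorphism from $G$ to a finite group sends each $y_i$ to an element of order $Kn_i$.
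\end{theorem}

Independent pairs will be supplied by the following special case of \cite[Theorem 7.1]{AMS}.

\begin{theorem}[Antol\'in--Minasyan--Sisto]\label{thm:AMS}
Let $G$ be a torsion-free hyperbolic group, let $N$ be a non-abelian subgroup, and let $\phi:N\to G$ be an injective homomorphism. Either $\phi$ is conjugation by an element of $G$, or there is $1\neq y\in N$ such that $y$ and $\phi(y)$ are independent in $G$.
\end{theorem}

A pair $(u,v)$ of words in $a$ and $b$ describes a potential automorphism $a\mapsto u$, $b\mapsto v$ of $N$.

\begin{definition}[Decided pairs]
The pair $(u,v)$ is \emph{decided} in a model $G$ if one of the following holds:
\begin{enumerate}[(a)]
\item some $g\in G$ satisfies $gag^{-1}=u$ and $gbg^{-1}=v$;
\item for some word $r$, exactly one of $r(a,b)$ and $r(u,v)$ is trivial in $G$.
\end{enumerate}
In case (b), the non-trivial one of these two elements is called a \emph{witness}.
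\end{definition}

\begin{proposition}\label{prop:decide}
Let $G$ be a model and let $(u,v)$ be a pair of words in $a$ and $b$. Then $(u,v)$ is decided in some extension $G'$ that has no new generators and satisfies $G'/N'=G/N$.
\end{proposition}
\begin{proof}
We may assume that the pair is not decided in $G$. Since (b) fails, the assignment $a\mapsto u$, $b\mapsto v$ defines an injective homomorphism $\phi:N\to G$. Since (a) fails, Theorem \ref{thm:AMS} provides a word $y=y(a,b)$ such that $y$ and $\phi(y)$ are independent. By Theorem \ref{thm:omnipotence}, there are a finite group $L$ and a homomorphism $\sigma:G\to L$ such that
\[
o(\sigma(y))=K\qquad\text{and}\qquad o(\sigma(\phi(y)))=K(|E|+1)\,.
\]
The word $y^{K|E|}$ is therefore killed by $\theta$ and by $\sigma$, but not by $\sigma\circ\phi$.

Let $r$ be an $|E||L|$-padding of $y^{K|E|}$ by $a$ and $b$. By Remark \ref{rem:padding}, $r$ too is killed by $\theta$ and $\sigma$, but not by $\sigma\circ\phi$. Hence $\theta$ and $\sigma$ descend to $G'=G/\ncl{r}$. In $G'$ the word $r(a,b)$ is trivial, whereas $r(u,v)$ has non-trivial image under $\sigma$.
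\end{proof}

\section{Finite quotients with few automorphisms}\label{sec:rigid}

The goal of this section is Proposition \ref{prop:refine}, which produces the next finite quotient in the construction. We start with the finite subgroup that is to be planted. The lemma below is a weak form of a theorem of Hartley and Robinson \cite{HR}. We include a proof, since it displays the argument with distinct orders in its simplest form.

\begin{lemma}\label{lem:finite}
Every finite group $P$ is a quotient of a finite group $\Phi_0$, such that every automorphism of $\Phi_0$ descends to an inner automorphism of $P$.
\end{lemma}
\begin{proof}
Choose a non-abelian finite simple group $S$ that is not a composition factor of $P$, and that has elements $s_g$ of pairwise distinct orders, indexed by $g\in P$. A large alternating group will do. Let $W=S^P\rtimes P$ be the regular wreath product, and put $y=(s_g)_{g\in P}\in S^P$. Now choose a non-abelian finite simple group $T$ that is not a composition factor of $W$, and set
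\[
\Phi_0=T^{W/\langle y\rangle}\rtimes W\,,
\]
where $W$ permutes the factors as it permutes the cosets of $\langle y\rangle$.

Let $\gamma\in\Aut(\Phi_0)$. By the choice of $T$, $\gamma$ preserves the base group and permutes its simple factors. The induced automorphism $\bar\gamma$ of $W$ therefore permutes the stabilisers of these factors, which are the conjugates of $\langle y\rangle$. After composing with an inner automorphism, we may assume that $\bar\gamma(\langle y\rangle)=\langle y\rangle$.

Likewise, $\bar\gamma$ preserves $S^P$ and permutes its simple factors. The projections of $\langle y\rangle$ to these factors have distinct orders, so $\bar\gamma$ preserves each factor. It follows that $w$ and $\bar\gamma(w)$ permute the factors in the same way, for all $w\in W$. As $P$ permutes them faithfully, $\bar\gamma$ induces the identity on $P$.
\end{proof}

To recognise a finite subgroup inside a profinite completion, we use two results from \cite{MZ}. Recall that a group $H$ is \emph{good} if $H^n(\wh H;A)\to H^n(H;A)$ is an isomorphism for every $n$ and every finite module $A$.

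\begin{theorem}[Minasyan--Zalesskii]\label{thm:MZ}
Virtually compact special hyperbolic groups are good and conjugacy separable.
\end{theorem}

The hypotheses pass to subgroups of finite index, so the conclusions do as well.

\begin{lemma}\label{lem:marker}
Let $H$ have a padded presentation with exactly one finite factor $\Phi=\Phi_0\times\langle z\rangle$, where $z$ has prime order $p$ and $p$ does not divide $|\Phi_0|$. Then:
\begin{enumerate}[(i)]
\item every element of order $p$ in $\wh H$ is conjugate to a power of $z$;
\item the centraliser of $z$ in $\wh H$ is $\Phi$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma \ref{lem:sc}, $H$ is residually finite, and we view it as a subgroup of $\wh H$.

Let $x\in\wh H$ have order $p$. Take any open normal subgroup $V$ with $x\notin V$ and $V\cap\Phi=1$, so that $V\cap H$ is torsion-free by Lemma \ref{lem:sc}(ii). Put $U=\langle x\rangle V$. If $U\cap H$ were torsion-free then, being hyperbolic, it would have finite cohomological dimension. By goodness so would its completion $U$, which is impossible because $x\in U$. Hence $U\cap H$ has a non-trivial finite cyclic subgroup, and this must map isomorphically to $U/V$. So $x$ is congruent modulo $V$ to an element of $H$ of order $p$. By Lemma \ref{lem:sc}(ii), that element is conjugate to a power of $z$. Letting $V$ shrink, we obtain (i) by compactness.

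Now suppose that $c\in\wh H$ commutes with $z$. Let $V$ be any open normal subgroup, and choose $h\in H\cap cV$. The elements $z$ and $h^{-1}zh$ lie in $H_V=H\cap\langle z\rangle V$, and they are conjugate in $\wh{H_V}=\langle z\rangle V$, by $h^{-1}c$. Since $H_V$ is conjugacy separable, $h^{-1}zh=kzk^{-1}$ for some $k\in H_V$. Then $hk\in C_H(z)=\Phi$ by Lemma \ref{lem:sc}(iv), and so $c\in\Phi V$. As $V$ was arbitrary, $c\in\Phi$.
\end{proof}

We treat several models simultaneously. This is what will make the profinite completion in Theorem \ref{thm:main} independent of $Q$.

\begin{proposition}\label{prop:refine}
For $1\leq i\leq s$, let $(G_i,\theta_i)$ be a saturated model over $(E,P)$, and let $Z_i$ be a finite set of non-trivial elements of $G_i$. There are a finite group $E'$, a surjection $\pi:E'\to E$, and lifts $\theta_i':G_i\to E'$ of the $\theta_i$, such that the following hold for $P'=\pi^{-1}(P)$:
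\begin{enumerate}[(i)]
\item $\theta_i'(N_i)=P'$, and $\theta'_i$ kills no element of $Z_i$;
\item every automorphism of $P'$ descends to $P$, where it acts as conjugation by an element of $E$;
\item the centraliser of $P'$ in $E'$ is contained in $\ker\pi$.
\end{enumerate}
\end{proposition}
\begin{proof}
Write $G_i=\F_i/\ncl{R_i}$ and $N_i=\langle a_i,b_i\rangle$, using disjoint alphabets. Represent the elements of each $Z_i$ by words in $\F_i$ of length at most $\ell$. Take $\Phi_0\to P$ from Lemma \ref{lem:finite}, and let $\Phi=\Phi_0\times\langle z\rangle$, where the order of $z$ is a prime $p$ not dividing $|\Phi_0|$. Consider the free product
\[
\F=\F_1*\cdots*\F_s*F(t_1,\ldots,t_q)*\Phi\,.
\]
Define a surjection $\psi:\F\to E$ that is $\theta_i$ on $\F_i$, is the given map on $\Phi_0$, kills $z$, and sends the $t_j$ to a generating set of $E$. Let $F_0$ be the free factor generated by the $t_j$ and by the generators of the $\F_i$ other than $a_i$ and $b_i$.

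We define a quotient $H$ of $\F$ by imposing all the $R_i$, together with $|E|$-paddings of the strings listed below. In each string, $n$ is a word in the indicated pair of generators, chosen so that $\psi$ kills the string. This is possible because each pair $a_i,b_i$ generates $P$. The padding is by the same pair, and has length at least $2\ell$.
\begin{enumerate}[(1)]
\item $c\,n(a_1,b_1)$, for $1\neq c\in\Phi$, and for $c\in\{a_i,b_i\}$ with $i>1$.
\item $c\,n(a_i,b_i)$, for $c\in\{a_1,b_1\}$ and $i>1$.
\item $t_j^\epsilon ct_j^{-\epsilon}\,n(a_1,b_1)$, for $c\in\{a_1,b_1\}$, $\epsilon=\pm1$ and all $j$, with the initial block protected.
\item $\omega\,n(a_1,b_1)$, where $\omega$ runs over a finite set that normally generates the kernel of $F_0\to E/P$.
\end{enumerate}
The resulting presentation is padded, and $\psi$ descends to $H$. By (1) and (2), all the $N_i$ have the same image $M$ in $H$, and $\Phi\leq M$. By (3), $M$ is normal. By (4), $\psi$ induces an isomorphism $H/M\to E/P$. Thus $M=\psi^{-1}(P)$ has finite index, and $\wh M$ is an open normal subgroup of $\wh H$. The map $\psi:M\to P$ is saturated, by Remark \ref{rem:saturated}.

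The elements of $Z_i$ survive in $H$. Indeed, suppose that a non-trivial word in $\F_i$ of length at most $\ell$ is trivial in $H$. The relator given by Lemma \ref{lem:sc}(i) cannot be one of the new ones, as they are too long, and it cannot come from another alphabet. So it belongs to $R_i$, and we may use it to shorten the word. By induction, the word is trivial in $G_i$.

We claim that every $\alpha\in\Aut(\wh M)$ acts on $P$ as conjugation by an element of $E$. By Lemma \ref{lem:marker}(i), after composing $\alpha$ with conjugation by an element of $\wh H$, we may assume that $\alpha(\langle z\rangle)=\langle z\rangle$. Lemma \ref{lem:marker}(ii) then gives $\alpha(\Phi)=\Phi$. Hence $\alpha$ preserves $\Phi_0$, the set of elements of $\Phi$ of order prime to $p$. Since $\psi(\Phi_0)=P$, the automorphism of $P$ induced by $\alpha$ is the one induced by $\alpha|_{\Phi_0}$. This is inner by Lemma \ref{lem:finite}, which proves the claim.

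Furthermore, the centraliser of $\wh M$ in $\wh H$ is trivial. It is contained in $\Phi$ by Lemma \ref{lem:marker}(ii), and no non-trivial element of $\Phi$ commutes with $a_1$, by Lemma \ref{lem:sc}(i).

It remains to pass to a finite quotient. For $j\geq|P|$, the subgroup $\wh M[j]$ is open and normal in $\wh H$, and is killed by $\psi$. Take $E'=\wh H/\wh M[j]$, with $\pi$ induced by $\psi$ and with the natural maps $\theta_i'$. Then $P'=\wh M/\wh M[j]$, and (i) holds for all large $j$. Automorphisms of $P'$ descend to $P$ by Remark \ref{rem:saturated}. As $j$ varies, those that violate (ii) form an inverse system of finite sets. Its limit is empty by the claim, so the sets are empty for all large $j$. The same reasoning applies to the elements of $E'$ that violate (iii), because $\wh M$ has trivial centraliser. Any sufficiently large $j$ therefore works.
\end{proof}

\section{Proof of the realisation theorem}\label{sec:proof}

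Fix a countably based profinite group $\Pi$. Write $\Pi=\varprojlim\Pi_k$, for a sequence of finite quotients starting with $\Pi_0=1$.

Let $X$ be the free group on $x_1,x_2,\ldots$. Every homomorphism $f:Q\to\Pi$ with $Q$ countable is described by a pair $(\Omega,h)$, where $Q=X/\Omega$ and $h:X\to\Pi$ is a homomorphism that kills $\Omega$. List the elements of $X$ as $w_1,w_2,\ldots$, allowing repetitions, so that $w_k\in\langle x_1,\ldots,x_k\rangle$. List also all pairs of words in $a$ and $b$ as $(u_k,v_k)$, for $k\geq0$.

\begin{definition}[Approximations]
The \emph{level-$k$ approximation} of $(\Omega,h)$ consists of the set $I=\{i\leq k\mid w_i\in\Omega\}$ and the homomorphism $h_k:\langle x_1,\ldots,x_k\rangle\to\Pi_k$ induced by $h$.
\end{definition}

As $(\Omega,h)$ varies, only finitely many approximations of each level occur. Each approximation of level $k+1$ determines one of level $k$, its \emph{truncation}.

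\begin{proof}[Proof of Theorem \ref{thm:main}]
For each $k$ we construct a finite group $E_k$ and a surjection $E_k\to\Pi_k$, with kernel $P_k$. For each approximation $\tau=(I,h_k)$ of level $k$, we also construct a saturated model $G_\tau$ over $(E_k,P_k)$, generated by $a,b,x_1,\ldots,x_k$, such that
\begin{equation}\label{eq:quotient}
G_\tau/N_\tau=\langle x_1,\ldots,x_k\mid w_i\ (i\in I)\rangle
\end{equation}
and the composite $G_\tau\to E_k\to\Pi_k$ sends $x_i$ to $h_k(x_i)$. To start, let $E_0=1$ and let the model be the free group on $a$ and $b$.

Suppose that level $k$ is complete. For each approximation $\tau'=(I',h_{k+1})$ of level $k+1$, take the model attached to its truncation and extend it three times.
\begin{enumerate}[(1)]
\item Adjoin $x_{k+1}$ by Lemma \ref{lem:moves}(i). Send it to an element of $E_k$ that has the same image in $\Pi_k$ as $h_{k+1}(x_{k+1})$.
\item If $k+1\in I'$, impose $w_{k+1}$ by Lemma \ref{lem:moves}(ii). This is allowed because $h_{k+1}(w_{k+1})=1$.
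\item Decide the pair $(u_k,v_k)$ by Proposition \ref{prop:decide}.
\end{enumerate}
The resulting model is saturated and satisfies \eqref{eq:quotient} for $\tau'$. In particular, $h_{k+1}$ defines a homomorphism from it to $\Pi_{k+1}$ that kills $a$ and $b$. We may therefore regard it as a saturated model over $(D,P_k)$, where $D$ is the fibre product $E_k\times_{\Pi_k}\Pi_{k+1}$ and $P_k$ is identified with $P_k\times1$. Let $Z_{\tau'}$ consist of its non-trivial elements that are products of at most $k$ letters, together with a witness for $(u_k,v_k)$ if there is one.

Apply Proposition \ref{prop:refine} to all of these models at once, and call the resulting pair $(E_{k+1},P_{k+1})$. Then $E_{k+1}/P_{k+1}=D/P_k=\Pi_{k+1}$. Finally, saturate each model over $(E_{k+1},P_{k+1})$ by Lemma \ref{lem:moves}(iii), and call the result $G_{\tau'}$. This completes level $k+1$.

The maps $E_{k+1}\to D\to E_k$ are surjective and carry $P_{k+1}$ onto $P_k$. Passing to inverse limits, we obtain an exact sequence of profinite groups
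\[
1\to P\to E\to\Pi\to1
\]
that depends only on $\Pi$.

Now let $f:Q\to\Pi$ be described by $(\Omega,h)$. Let $G$ be the direct limit of the models attached to its approximations, and let $N=\langle a,b\rangle\lhd G$. The group $G$ is torsion-free, being a direct limit of torsion-free groups, and $N$ is infinite by Lemma \ref{lem:sc}(i). By \eqref{eq:quotient}, $G/N=Q$. The maps to the $E_k$ assemble into a homomorphism $\theta:G\to E$, which sends $N$ to a dense subgroup of $P$ and induces $f$ on the quotients. Every non-trivial element of $G$ is represented in $Z_{\tau'}$ at all large levels, so $\theta$ is injective. In particular, $N$ is residually finite and $|P_k|\to\infty$.

Each map $N\to P_k$ is saturated, by Remark \ref{rem:saturated}. Hence every finite quotient of $N$ factors through some $P_k$, which means that $\wh N=P$.

We next show that conjugation identifies $E$ with $\Aut(P)$. If $e\in E$ centralises $P$, then its image in $E_{k+1}$ centralises $P_{k+1}$. Its image in $E_k$ is then trivial, by Proposition \ref{prop:refine}(iii). This holds for every $k$, so $e=1$. Conversely, let $\alpha\in\Aut(P)$. By saturation, $\alpha$ descends to every $P_{k+1}$. By Proposition \ref{prop:refine}(ii), it therefore acts on $P_k$ as an element of $D$, and $D$ acts on $P_k$ through $E_k$. The sets of elements of $E$ that act on $P_k$ as $\alpha$ does are thus non-empty, closed and nested. Any element of their intersection induces $\alpha$. So $E\to\Aut(P)$ is a continuous bijection of profinite groups, and $\Out(P)=E/P=\Pi$.

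Lastly, we show that conjugation identifies $G$ with $\Aut(N)$. An element of $G$ that centralises $N$ has image centralising $P$, and so is trivial. Let $\phi\in\Aut(N)$, and choose $k$ with $\phi(a)=u_k$ and $\phi(b)=v_k$. Suppose that $(u_k,v_k)$ had a witness after step (3). The chosen witness survives in $E_{k+1}$, and hence in $G$. So there is a word $r$ such that exactly one of $r(a,b)$ and $\phi(r(a,b))$ is trivial in $N$, which is absurd. The pair was therefore decided by a conjugating element, and $\phi$ is conjugation by its image in $G$.

Thus $\Out(N)=G/N=Q$. The natural map $\Out(N)\to\Out(\wh N)$ is the map $G/N\to E/P$ induced by $\theta$, which is $f$.
\end{proof}

The other two theorems follow at once.

\begin{proof}[Proof of Theorem \ref{thm:BW}]
Apply Theorem \ref{thm:main} with $\Pi=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:CSP}]
If $C$ is the congruence kernel for $N$, then $\wh Q/C$ is a closed subgroup of $\Out(\wh N)$, and so is countably based. Conversely, if $\Pi=\wh Q/C$ is countably based, apply Theorem \ref{thm:main} to the natural map $Q\to\Pi$. When $Q$ is finitely generated, $\wh Q$ is itself countably based, so we may take $C=1$.
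\end{proof}

\end{document}
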